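# The moving interface of the Gauss curvature flow is analytic for every convex initial body

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a convex body in $\mathbb R^{n+1}$ move by the $p$-th power of its Gauss curvature, with $n\ge2$ and $p>1/n$. Its flat sides persist for a positive time. Smoothness of their boundaries has been known only for initial data that are already regular and non-degenerate there. We remove all assumptions on the initial body. Wherever the boundary of a flat side has left its initial position, it is real analytic in space, smooth in time and positively curved, and the pressure is non-degenerate. This holds until the flat side disappears, which it always does at a single point.

## 1. Introduction

Fix $n\ge2$ and $p>1/n$, and put
$$\sigma=n-\tfrac1p\in(0,n).$$
Let $K_0\subset\mathbb R^{n+1}$ be a compact convex set with non-empty interior. Let $K_t$, $0\le t<T_*$, be its evolution with inward normal speed $\mathcal K^p$, where $\mathcal K$ is the Gauss curvature. Solutions are understood in the viscosity sense of Andrews [A3].

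Suppose $K_0$ has a flat side. Choose coordinates so that $K_0\subset\{y_{n+1}\ge0\}$ and this side lies in $\{y_{n+1}=0\}$. Define
$$v(y,t)=\inf\{y_{n+1}:(y,y_{n+1})\in K_t\}\in[0,\infty],\qquad F_t=\{y\in\mathbb R^n: v(y,t)=0\},$$
$$\Gamma_t=\partial F_t,\qquad T=\sup\{t:\operatorname{int}F_t\neq\emptyset\},\qquad g=\Big(\frac{\sigma+1}{\sigma}\,v\Big)^{\frac{\sigma}{\sigma+1}}.$$
We call $\Gamma_t$ the *interface* and $g$ the *pressure*. Hamilton [H] and Andrews [A3] showed that $T>0$.

### Previous results

The known theorems on smoothness of $\Gamma_t$ assume non-degenerate initial data. In the formulation of [HWZ1], this means:

* $\Gamma_0$ and the nearby level sets of $v(\cdot,0)$ have principal curvatures bounded above and below by positive constants;
* $|Dg(\cdot,0)|$ is bounded above and below by positive constants on $\Gamma_0$;
* $g(\cdot,0)$ lies in a weighted $C^{2+\alpha}$ space up to $\Gamma_0$, and $\partial K_0$ is smooth and positively curved away from its flat sides, which are separated.

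Under hypotheses of this kind, Daskalopoulos and Hamilton [DH] proved short-time smoothness; see also Chau and Weinkove [CW]. Smoothness on all of $(0,T)$ is due to Daskalopoulos and Lee [DL2] for $n=2$, $p=1$, and to Kim, Lee and Rhee [KLR] for $n=2$, $\frac12<p\le1$. The most general result is that of Huang, Wang and Zhou [HWZ1], which covers all $n\ge 2$ and $p>1/n$. Under the same hypotheses they also found the optimal regularity of $g$ [HWZ2].

For general initial data much less is known. Andrews [A2] proved that $\partial K_t$ is $C^{1,1}$ when $n=2$, $p=1$. Daskalopoulos and Savin [DS] proved $C^{1,\alpha}$ estimates for the hypersurface, in particular over $\operatorname{int}F_0$. These results do not give smoothness of $\Gamma_t$. Moreover, the interface can stay still for a positive waiting time, as Chopp, Evans and Ishii showed [CEI].

### New results

**Theorem 1.** *Let $K_0$ be any convex body with a flat side, let $0<t_0<T$, and let $y_0\in\Gamma_{t_0}\setminus\Gamma_0$. The following hold near $(y_0,t_0)$.*

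1. *The set $\Gamma=\bigcup_t\Gamma_t\times\{t\}$ is a $C^\infty$ hypersurface. Each $\Gamma_t$ is real analytic and has positive principal curvatures.*
2. *The pressure $g$ is $C^1$ in $(y,t)$ up to $\Gamma$ from the side $\{v>0\}$, and $Dg\ne0$ on $\Gamma$. If $2/\sigma$ is an integer, $g$ is $C^\infty$ up to $\Gamma$.*
3. *$\Gamma_t$ moves inward with normal speed $\big(\sigma^{-1}|Dg|^{1+\sigma}\mathcal K_{\Gamma_t}\big)^p>0$, where $\mathcal K_{\Gamma_t}$ is its Gauss curvature in $\mathbb R^n$.*

The restriction $y_0\notin\Gamma_0$ cannot be dropped: every convex body $F\subset\mathbb R^n$ occurs as a flat side that stays fixed for a positive time (see (F3) below). To my knowledge, analyticity is new even for non-degenerate data with $n=2$, $p=1$.

**Theorem 2.** *For every $K_0$, the set $\bigcap_{t<T}F_t$ is a single point, and $F_t=\emptyset$ for $T<t<T_*$.*

**Corollary 3.** *Write $d(y)=\operatorname{dist}(y,F_0)$. Assume one of the following.*

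* *(a) Each point of $\Gamma_0$ lies on the boundary of a ball containing $F_0$, and $v(y,0)/d(y)^{(n+1)/\sigma}\to\infty$ as $d(y)\downarrow0$.*
* *(b) $\sigma<2$, and $v(y,0)/d(y)^{2/\sigma}\to\infty$ as $d(y)\downarrow0$.*

*Then the conclusions of Theorem 1 hold on all of $\Gamma_t$, for every $t\in(0,T)$.*

Non-degenerate data have $v(\cdot,0)\approx d^{(\sigma+1)/\sigma}$ and satisfy (a). So Corollary 3 contains the main theorem of [HWZ1].

Case (b) covers every polytope when $(n-2)p<1$. For instance, under the Gauss curvature flow in $\mathbb R^3$, each face of a convex polyhedron is instantly bounded by an analytic curve of positive curvature. It remains so until it shrinks to a point. When $(n-2)p>1$, edges can persist [DS], so the local form of Theorem 1 is needed even for a cube.

We make no claim about the junction of the moving and waiting parts of $\Gamma_t$, or about the limiting shape of $F_t$ as $t\to T$.

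### Method

The basic idea comes from the work of Huang, Tang and Wang on the Monge–Ampère obstacle problem [HTW], which builds on Savin's work [Sa]. By duality, the free boundary becomes a conical singularity. A power of the radial variable then turns the equation into a uniformly elliptic one with a singular term $\zeta_s/s$. In their model equation, Hölder continuity of that term and an even reflection give $C^{2,\alpha}$ regularity.

This change of variables was applied to the flow in [HWZ1]. There, uniform parabolicity is propagated from the initial data. Our main task is to show that the flow creates it, locally. The Harnack inequality controls the speed, and a Pogorelov estimate bounds the radii of curvature from above. The essential new step is Proposition 9, a local maximum principle that upgrades an arbitrarily small power decay to the sharp one.

Constants $c,C>0$ may change from line to line, and $a\approx b$ means $cb\le a\le Cb$. We use the standard interior theory of uniformly parabolic equations (Krylov–Safonov, Evans–Krylov and Schauder), as in [L].

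## 2. Global estimates

Let $h(N,t)=\max_{Y\in K_t}N\cdot Y$ for $N\in\mathbb R^{n+1}$. By a *smooth flow* we mean a smooth solution with positive curvature. For such a flow and any unit vector $e$, the function $u(X,t)=h(e+X,t)$ on $e^\perp$ satisfies
$$-u_t(\det D^2u)^p=(1+|X|^2)^{-m/2},\qquad m=(n+2)p-1=p(\sigma+2).\tag{1}$$

We use three known facts.

**(F1)** [A3, Theorem 15 and its proof]. The bodies $K_t$ are uniquely determined, decreasing and continuous in $t$, and they shrink to a point as $t\to T_*$. On each interval $[0,t_1]\subset[0,T_*)$ they are a uniform limit of smooth flows.

**(F2)** (Harnack inequality [Ch, A1]). Put $\kappa=1/(np+1)$. For a smooth flow, $-t^{1-\kappa}h_t(N,t)$ is non-decreasing in $t$. Equivalently, $h(N,\cdot)$ is a concave function of $t^\kappa$, and this property passes to the limit. Hence, wherever $h_t$ exists and $0<t<t'<T_*$,
$$\kappa\,\frac{h(N,0)-h(N,t)}{t}\ \le\ -h_t(N,t)\ \le\ \kappa t^{\kappa-1}\,\frac{h(N,t)-h(N,t')}{t'^\kappa-t^\kappa}.\tag{2}$$

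**(F3)** (Persistence; cf. [H, A3, CEI]). If $F_t$ has interior, so does $F_{t'}$ for some $t'>t$.

We recall the barrier for (F3). Let $k\ge2n/\sigma$ be an even integer. Let $\mathcal B$ be a smooth convex body whose boundary near $0$ is $y_{n+1}=|y|^k$. At $Y\in\partial\mathcal B$, with outer unit normal $\nu$, one has $\mathcal K^p\le C\,Y\cdot\nu$. So translates of $\lambda(t)\mathcal B$, with $\lambda'=-C\lambda^{-np}$, are inner barriers. This proves (F3). It also shows that the flat side of $(F\times\{0\})+\mathcal B$ equals $F$ for a positive time.

**Lemma 4.** *Let $u$ be $C^2$ and convex on a bounded convex set $S\subset\mathbb R^n$. If $\operatorname{osc}_Su\le\lambda$ and $\det D^2u\ge k>0$, then $k|S|^2\le C_n\lambda^n$.*

*Proof.* By John's lemma, after a unimodular affine map $S$ contains a ball $B_R$ with $R^n\approx|S|$. On $B_{R/2}$ we have $|Du|\le2\lambda/R$. Hence $k|B_{R/2}|\le|Du(B_{R/2})|\le C(\lambda/R)^n$. ∎

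The next lemma is the parabolic Pogorelov estimate; see [GH] and [HWZ1, Lemma 3.2].

**Lemma 5.** *Let $u$ be a smooth solution of $-u_t(\det D^2u)^p=e^{\psi(X)}$, with $D^2u>0$, on $\Omega\times(t',t'']$. Suppose that $S=\{u\le0\}$ is compact. Then $|u||D^2u|\le C$ on $S$, where $C$ depends only on $n$, $p$ and $\sup_S(|u|+|Du|+|D\psi|+|D^2\psi|)$.*

*Proof.* Let $L=u_t^{-1}\partial_t+pu^{ij}\partial_{ij}$, where $(u^{ij})=(D^2u)^{-1}$. Maximize
$$G=\log(-u)+\log u_{\xi\xi}+\tfrac12u_\xi^2$$
over $S$ and over unit vectors $\xi$. We may assume $\xi=e_1$ at the maximum. After a unimodular linear change of variables preserving $\partial_1$, we may also assume that $D^2u$ is diagonal there. At that point
$$Lu=1+np,\qquad Lu_1=\psi_1,\qquad Lu_{11}\ge\psi_{11}+p\sum_{i,j}\frac{u_{1ij}^2}{u_{ii}u_{jj}},$$
and $u_i/u=-u_{11i}/u_{11}$ for $i\ge2$. After this substitution, the third-order terms in $LG$ have non-negative sum. Therefore
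$$0\ge LG\ge\frac{1+np}{u}-\frac{pu_1^2}{u^2u_{11}}+\frac{\psi_{11}}{u_{11}}+pu_{11}+u_1\psi_1 .$$
Multiplying by $u^2u_{11}$ gives a bound for $|u|u_{11}$. ∎

Define the open set
$$\mathcal U=\{(N,t):0<t<T_*,\ h(N,t)<h(N,0)\}.$$

**Proposition 6.** *On $\mathcal U$, the function $h$ is smooth, $D^2h>0$ on $N^\perp$, and (1) holds. For each $t_1<T_*$ there is $C$ such that*
$$\big(h(N,0)-h(N,t)\big)\,|D^2h(N,t)|\le C\qquad\text{on }\mathcal U\cap\{t\le t_1\}.\tag{3}$$

*Proof.* First consider a smooth flow, with $B_r(O)\subset K_{t_1}$. Take $Z\in\operatorname{int}K_0\setminus K_{t_1}$, and put $e=(Z-O)/|Z-O|$. If $t\le t_1$ and $h(N,t)\le Z\cdot N$, then
$$r|N|\le(Z-O)\cdot N\le(\operatorname{diam}K_0)\,e\cdot N .$$
Let $u(X,t)=h(e+X,t)-Z\cdot(e+X)$. Then $|X|\le C$ on $\{u\le0\}$, and $u>0$ at $t=0$. Also $|Du|\le\operatorname{diam}K_0$. So Lemma 5 applies.

By homogeneity and the identity $D^2h\,N=0$, we get $(Z\cdot N-h)|D^2h|\le C$ for all $N\neq0$ and $t\le t_1$. Taking the supremum over $Z$ gives (3). The constant depends only on $n,p,r$ and $\operatorname{diam}K_0$.

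Now approximate as in (F1). On compact subsets of $\mathcal U$, the speeds of the approximating flows are bounded above and below by (2). Their radii of curvature are bounded above by (3), and hence below by (1). So the equation
$$u_t=-(1+|X|^2)^{-m/2}(\det D^2u)^{-p}$$
is uniformly parabolic. It is also concave in $D^2u$. The Evans–Krylov and Schauder estimates give smooth convergence on $\mathcal U$. ∎

In particular, if $(N,t)\in\mathcal U$, then $Dh(N,t)$ is the only point of $K_t$ with outer normal $N$. The hypersurface $\partial K_t$ is smooth near that point, and there
$$\mathcal K^p=-h_t(N,t)/|N|.\tag{4}$$

Let $h_{F_t}$ denote the support function of $F_t$. If $F_t\ne\emptyset$, then
$$h((\xi,-z),t)\downarrow h_{F_t}(\xi)\quad\text{as }z\to\infty,\tag{5}$$
locally uniformly in $\xi\in\mathbb R^n$. So $h_{F_t}(\xi)$ is concave in $t^\kappa$ as long as $F_t\neq\emptyset$.

**Lemma 7.** *Suppose $t<T_*$, $F_t\ne\emptyset$ and $h_{F_t}(\xi)<h_{F_0}(\xi)$. Then exactly one point of $F_t$ has outer normal $\xi$.*

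*Proof.* By (3) and (5), $h_{F_t}$ is $C^{1,1}$ near $\xi$. In particular it is differentiable at $\xi$. ∎

**Proof of Theorem 2.** If $T=T_*$, use (F1). Otherwise $F_T=\bigcap_{t<T}F_t$ is non-empty, and it has empty interior by (F3). So for some unit vector $\xi$, the width $h_{F_t}(\xi)+h_{F_t}(-\xi)$ vanishes at $t=T$.

This width is positive at $t=0$. After replacing $\xi$ by $-\xi$ if necessary, we have $h_{F_T}(\xi)<h_{F_0}(\xi)$. Every point of $F_T$ has outer normal $\xi$, so $F_T$ is a point by Lemma 7.

Finally, the width is non-negative and concave in $t^\kappa$ while $F_t\neq\emptyset$. Hence $F_t=\emptyset$ for $t>T$. ∎

## 3. The flow creates non-degeneracy

Fix $(y_0,t_0)$ as in Theorem 1, so that $y_0\in\operatorname{int}F_0$. Fix $t_1\in(t_0,T)$. Choose coordinates in $\mathbb R^n$ such that $B_r(0)\subset F_{t_1}$ and $y_0=|y_0|e_n$. Choose $\delta\in(0,r/4)$ with
$$B_{3\delta}(y_0)\subset F_0,\qquad [t_0-3\delta,t_0+3\delta]\subset(0,t_1).$$
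Constants may now depend on these data.

For $X=(x,z)\in\mathbb R^{n-1}\times[0,\infty)$, put $\xi=(x,1)$ and
$$w(x,z,t)=h((\xi,-z),t),\qquad \phi(x,t)=h_{F_t}(\xi)=\lim_{z\to\infty}w(x,z,t).$$
In this chart the conical singularity lies at $z=\infty$.

For $\delta'\le2\delta$, let $\mathcal D(\delta')$ be the set of $(x,z,t)$ for which $(\xi,-z)$ is an outer normal to $K_t$ at some point $(y,V)$ with
$$|y-y_0|^2+(t-t_0)^2\le\delta'^2.$$
This set is closed. On $\mathcal D(2\delta)$ we have
$$r|\xi|\le w=\xi\cdot y-zV\le|y_0|+2\delta|\xi|-zV$$
and
$$w(x,z,0)\ge\xi\cdot y+\delta|\xi|\ge w(x,z,t)+\delta .$$
So Proposition 6 applies on $\mathcal D(2\delta)$. Using (2) with $t'=t_1$, the inequality $w(\cdot,t_1)\ge0$, and (3), we obtain
$$|x|\le C,\qquad 0\le zV\le C,\qquad -w_t\approx1,\qquad |D^2h((\xi,-z),t)|\le C\qquad\text{on }\mathcal D(2\delta).\tag{6}$$
The contact point is a smooth function of $(X,t)$ there. With $y=(y',y_n)$, it is given by
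$$y'=D_xw,\qquad y_n=w-X\cdot Dw,\qquad V=-w_z .\tag{7}$$

We first prove a rough decay estimate. Define $\varepsilon\in(0,\frac14)$ by $4\varepsilon=\sigma/(n+1/p)$.

**Lemma 8.** *On $\mathcal D(\delta)\cap\{z\ge1\}$ we have $zV\le Cz^{-4\varepsilon}$.*

*Proof.* Fix such a point $(x,z,t)$, with contact point $(\bar y,V)$. We may assume $V>0$. Put $\lambda=c_0zV$ with $c_0$ small, and let $S$ be the open ball $(1-\lambda)\bar y+\lambda B_r(0)$.

For $y\in S$ we have $|y-\bar y|\le C\lambda\le\delta$. Convexity and the supporting plane at $(\bar y,V)$ give
$$V\ge v(y,t)\ge V-|\xi|\,|y-\bar y|/z\ge V/2\qquad\text{on }S.$$

Let $q$ be a subgradient of $v(\cdot,t)$ at $y\in S$. Since $v=0$ on $B_r(0)$,
$$r|q|+v(y,t)\le q\cdot y\le|y_0|q_n+2\delta|q| .$$
Thus $q_n>0$, and the normal $N=(q,-1)/q_n$ corresponds to a point of $\mathcal D(2\delta)$. Hence $v(\cdot,t)$ is smooth on $S$, and $|N|\,v(y,t)\le C$ by (6). Then (4) and (6) give
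$$\det D^2v\ge\mathcal K\ge cV^{1/p}\qquad\text{on }S.$$

Lemma 4 now yields
$$(zV)^{2n}\le CV^{\sigma}=C(zV)^\sigma z^{-\sigma}.$$
Since $2n-\sigma=n+1/p$, the lemma follows. ∎

**Proposition 9.** *On $\mathcal D(\delta/2)\cap\{z\ge1\}$ we have $V\le Cz^{-1-\sigma}$.*

*Proof.* Let
$$L=w_t^{-1}\partial_t+pw^{ij}\partial_{ij},\qquad \psi=-\tfrac m2\log(1+|X|^2).$$
For covectors write $\langle A,B\rangle=w^{ij}A_iB_j$, with norm $\|\cdot\|$. Equation (1) gives $Lw_i=\psi_i$. In particular
$$LV=\frac{mz}{1+|x|^2+z^2}\ge\frac{p(2+\sigma)}{z}\,(1-Cz^{-2}).\tag{8}$$

*The cutoff.* We cut off in the position of the contact point, using
$$\eta=\delta^2-|y-y_0|^2-(t-t_0)^2 .$$
By (7), $Ly_i=\psi_i$ for $i<n$, and $Ly_n=1-np-X\cdot D\psi$. These quantities are bounded, and so is $Lt=1/w_t$.

Moreover $\|Dy_i\|^2=w_{ii}=h_{ii}$ for $i<n$. Since $Dy_n=-D^2w\,X$ and $D^2h\,N=0$, we also have $\|Dy_n\|^2=D^2w(X,X)=h_{nn}$. Hence (6) gives
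$$|L\eta|+\|D\eta\|\le C\qquad\text{on }\mathcal D(\delta).\tag{9}$$

*The test function.* Put
$$\Phi(z)=(1+\sigma)\log z+\frac{z^{-\varepsilon}}{\varepsilon},\qquad a(z)=z\Phi'(z)=1+\sigma-z^{-\varepsilon},\qquad \beta=\frac\sigma\varepsilon .$$
For $\mu>0$ let $W=V-\mu$, and consider
$$Q=We^{\Phi(z)}\eta^\beta\qquad\text{on }\mathcal D(\delta)\cap\{z\ge1,\ V\ge\mu\}.$$
This set is compact, because $zV\le C$. It suffices to bound $Q$ independently of $\mu$.

For any fixed $z_0$, $Q$ is bounded on $\{z\le z_0\}$. So suppose that $Q$ has a positive maximum at a point with $z>z_0$, where $z_0$ is large. This is an interior point. There, set
$$A=\frac{DW}{W},\qquad B=\frac{Dz}{z},\qquad E=\beta\,\frac{D\eta}{\eta},\qquad\Theta=\frac1{zW}.$$
The first derivative test gives $A+aB+E=0$. Since $W_i=-w_{zi}$, we also have the identity $\langle A,B\rangle=-\Theta$. Therefore
$$\|A\|^2=a\Theta-\langle A,E\rangle,\qquad a\|B\|^2=\Theta-\langle B,E\rangle .$$
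As $\sigma\le a\le1+\sigma$, it follows that $\|A\|+\|B\|\le C(\sqrt\Theta+\|E\|)$. By (9), $\|E\|\le C/\eta$.

Using (8), (9) and $a'>0$, the second derivative test gives
$$\begin{aligned}0\ge L\log Q&=\frac{LV}{W}-p\|A\|^2+p(za'-a)\|B\|^2+\beta L\log\eta\\
&\ge p\,\Theta\,\big(2+\sigma-Cz^{-2}-a-1\big)-\frac{C\sqrt\Theta}{\eta}-\frac{C}{\eta^2}\\
&\ge\frac p2\,z^{-\varepsilon}\,\Theta-\frac{C\sqrt\Theta}{\eta}-\frac C{\eta^2}.\end{aligned}$$
The last step holds if $z_0$ is large. Hence $\eta\sqrt\Theta\le Cz^{\varepsilon}$.

On the other hand, Lemma 8 gives $\sqrt\Theta\ge(zV)^{-1/2}\ge cz^{2\varepsilon}$. So $\eta\le Cz^{-\varepsilon}$ at the maximum, and
$$Q\le C\,(zV)\,z^{\sigma}\eta^{\beta}\le C.$$
Now let $\mu\to0$. ∎

## 4. Uniform parabolicity

Any outer normal to $F_{t_0}$ at $y_0$ has positive last component. Write one as $(x_0,1)$. By Lemma 7, $y_0$ is the only point of $F_{t_0}$ with this normal.

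Suppose $(x_k,z_k,t_k)\to(x_0,\infty,t_0)$, and let $(y_k,V_k)$ be corresponding contact points. Then $z_kV_k\le C$ and $(x_k,1)\cdot y_k\ge\phi(x_k,t_k)$. The function $\phi$ is continuous near $(x_0,t_0)$, being Lipschitz in $x$ and concave in $t^\kappa$. It follows that $(y_k,V_k)\to(y_0,0)$.

So $\mathcal D(\delta/2)$ contains all $(x,z,t)$ with $(x,t)$ near $(x_0,t_0)$ and $z$ large. At these points, (1), (6) and Proposition 9 give
$$-w_t\approx1,\qquad D_x^2w\le CI,\qquad 0<w-\phi\le Cz^{-\sigma},\qquad\det D^2w\approx z^{-2-\sigma}.\tag{10}$$
In particular $\phi(\cdot,t)$ is uniformly $C^{1,1}$ near $x_0$.

**Proposition 10.** *For $(x,t)$ near $(x_0,t_0)$ and $z$ large,*
$$M:=\begin{pmatrix}D_x^2w&-z^{1+\sigma/2}D_xw_z\\ -z^{1+\sigma/2}(D_xw_z)^{\mathsf T}&z^{2+\sigma}w_{zz}\end{pmatrix}\approx I .$$

*Proof.* Fix $(\bar x,\bar t)$ near $(x_0,t_0)$, and let
$$u(x,z,t)=w(x,z,t)-\phi(\bar x,\bar t)-D\phi(\bar x,\bar t)\cdot(x-\bar x).$$
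We claim that for $x$ near $\bar x$ and $z$ large,
$$u(x,z,\bar t)\approx|x-\bar x|^2+z^{-\sigma}.\tag{11}$$
The upper bound follows from (10). For the lower bound we work at time $\bar t$. Let $\lambda=u(x,z,\bar t)$, which is positive and small.

Since $u\ge0$ and $D_x^2u\le CI$, a second difference gives $u(x+e,z,\bar t)\le2\lambda+C|e|^2$ for small $e$. Since $u$ is non-increasing in $z$, we have $0\le u\le C\lambda$ on $B_{\sqrt\lambda}(x)\times[z,2z]$. Lemma 4 gives
$$z^{-2-\sigma}\lambda^{n-1}z^2\le C\lambda^n,\qquad\text{that is,}\qquad z^{-\sigma}\le C\lambda.$$

Next let $z_\lambda=\lambda^{-1/\sigma}$. By (10) and convexity, $0\le u\le C\lambda$ on
$$\operatorname{conv}\big(B_{\sqrt\lambda}(\bar x)\cup\{x\}\big)\times[z_\lambda,2z_\lambda].$$
This set has volume at least $c\lambda^{(n-2)/2}|x-\bar x|z_\lambda$. Lemma 4 gives $|x-\bar x|^2\le C\lambda$. This proves (11).

For large $Z$, rescale:
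$$\tilde u(x,z,t)=Z^\sigma u\big(\bar x+Z^{-\sigma/2}x,\ Zz,\ \bar t+Z^{-\sigma}t\big).$$
On any fixed compact subset of $\{z>0,\ t\le0\}$, once $Z$ is large, we have
$$\tilde u\approx|x|^2+z^{-\sigma}+|t|,$$
with constants independent of the subset. Also
$$-\tilde u_t(\det D^2\tilde u)^p=\Big(z^2+Z^{-2}\big(1+|\bar x+Z^{-\sigma/2}x|^2\big)\Big)^{-m/2}.$$

Choose a fixed $R$ with $\tilde u(0,1,0)+1-R\le-1$. Inside a large fixed box, the set $\{\tilde u+z-R\le0\}$ is confined to
$$\{|x|\le C,\ c\le z\le R,\ -C\le t\le0\}.$$
There $D\tilde u$ is bounded, by convexity. Lemma 5, applied to $\tilde u+z-R$, gives $D^2\tilde u(0,1,0)\le CI$. This says that $M(\bar x,Z,\bar t)\le CI$. Since $\det M\approx1$ by (10), the proposition follows. ∎

Following [HTW, HWZ1], put
$$s=\frac2\sigma z^{-\sigma/2},\qquad\zeta(x,s,t)=w(x,z,t),\qquad b=1+\frac2\sigma .$$
From now on the index $n$ on a derivative refers to $s$. For a function $U(x,s,t)$ define
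$$M[U]=D^2U+b\,\frac{U_s}{s}\,e_n\otimes e_n .$$
The chain rule gives $M=M[\zeta]$ and $\zeta_s/s=\frac\sigma2z^{1+\sigma}V$. Equation (1) becomes
$$\zeta_t=-f\,(\det M[\zeta])^{-p},\qquad f=\Big(1+(1+|x|^2)\,(\sigma|s|/2)^{4/\sigma}\Big)^{-m/2}.\tag{12}$$
We have proved that near $(x_0,0,t_0)$, for $s>0$,
$$M[\zeta]\approx I,\qquad-\zeta_t\approx1,\qquad0\le\zeta_s/s\le C.\tag{13}$$
Extend $\zeta$ evenly in $s$, with $\zeta(x,0,t)=\phi(x,t)$. By (13), the extension has bounded weak derivatives $D^2\zeta$ and $\zeta_t$.

## 5. Regularity at $s=0$

We write $C^\gamma$ and $C^{2+\gamma}$ for the parabolic Hölder spaces, and $[U]_{2+\gamma}=[D^2U]_\gamma+[U_t]_\gamma$. Put
$$Q_r^+=\{|x|<r,\ 0<s<r,\ -r^2<t\le0\},\qquad Q_r=\{|x|<r,\ |s|<r,\ |t|<r^2\}.$$
We also use translates of these cylinders in $(x,t)$.

### 5.1. A Hölder estimate

The next lemma allows singular tangential drifts. Related estimates appear in [DL1].

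**Lemma 11.** *Let $\mathcal L=-\partial_t+a^{ij}\partial_{ij}+s^{-1}\beta^i\partial_i$ have continuous coefficients in $Q_1^+$, with*
$$\Lambda^{-1}I\le(a^{ij})\le\Lambda I,\qquad|\beta^i|\le\Lambda,\qquad\beta^n\ge2a^{nn}.$$
*There is $\gamma_0=\gamma_0(n,\Lambda)\in(0,1)$ with the following property. If $0<\gamma\le\gamma_0$, and $U$ is bounded and smooth in $Q_1^+$ with $|\mathcal LU|\le As^{\gamma-2}$, then*
$$\|U\|_{C^\gamma(Q^+_{1/2})}\le C(n,\Lambda,\gamma)\,\big(\sup|U|+A\big).$$

*Proof.* Let $Q'=\{|x|<\frac12,\ \frac14<s<\frac34,\ -\frac34<t<-\frac12\}$. Suppose first that $U\ge0$, that $\mathcal LU\le0$, and that $U\ge1$ on at least half of $Q'$ in measure. We show that $U\ge\theta(n,\Lambda)>0$ in $Q_{1/4}^+$.

For each small $d>0$, the interior weak Harnack inequality gives $U\ge c_d>0$ on
$$\{|x|\le\tfrac12,\ d\le s\le\tfrac12,\ -\tfrac14\le t\le0\}.$$
Fix $|\bar x|<\frac14$ and $-\frac1{16}<\bar t\le0$. On the cylinder $\{|x-\bar x|<\frac14,\ 0<s<d,\ \bar t-\frac1{16}<t\le\bar t\}$ consider
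$$\Psi=1-16\big(|x-\bar x|^2+\bar t-t\big)-\frac{d-s}{2d}.$$
If $d=d(n,\Lambda)$ is small, then $\mathcal L\Psi\ge\beta^n/(2ds)-C/s\ge0$. Also $\mathcal L(1/s)\le0$.

For $\mu>0$, the function $U+\mu/s-c_d\Psi$ is therefore a supersolution. It is non-negative near $s=0$ and on the rest of the parabolic boundary, so it is non-negative throughout. Letting $\mu\to0$ gives $U(\bar x,s,\bar t)\ge c_d/2$ for $0<s<d$. So we may take $\theta=c_d/2$.

Now let $U$ be as in the statement. One of $U-\inf U$ and $\sup U-U$ is at least $\frac12\operatorname{osc}U$ on half of $Q'$. Since $\mathcal Ls^\gamma\ge\gamma\Lambda^{-1}s^{\gamma-2}$, adding $A\Lambda\gamma^{-1}(1-s^\gamma)$ to this function produces a non-negative supersolution. Hence
$$\operatorname{osc}_{Q^+_{1/4}}U\le(1-\theta/2)\operatorname{osc}_{Q_1^+}U+A\Lambda/\gamma .$$

Under parabolic scaling by a factor $r$, the class of operators is preserved and $A$ becomes $Ar^\gamma$. For small $\gamma_0$, iteration gives $\operatorname{osc}_{Q_r^+}U\le Cr^\gamma(\sup|U|+A)$. The same holds about every point of $\overline{Q^+_{1/2}}\cap\{s=0\}$.

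On cylinders of size comparable to their distance from $\{s=0\}$, the rescaled operator has bounded coefficients. The interior Krylov–Safonov estimate applies there. Combining the two estimates proves the lemma, after decreasing $\gamma_0$. ∎

**Proposition 12.** *For some $\gamma>0$, $\zeta\in C^{2+\gamma}$ near $(x_0,0,t_0)$.*

*Proof.* Put $H=\zeta_s/s$ and $(a^{ij})=-p\,\zeta_t\,M[\zeta]^{-1}$. Differentiate the logarithm of (12) in $s$, and use
$$\zeta_{sij}=sH_{ij}+\delta_{in}H_j+\delta_{jn}H_i.$$
For $s>0$ this gives
$$-H_t+a^{ij}H_{ij}+\frac{2a^{nj}H_j+b\,a^{nn}H_s}{s}=-\zeta_t\,\frac{(\log f)_s}{s}=O(s^{4/\sigma-2}).$$
By (13) and Lemma 11, $H$ is Hölder continuous up to $s=0$. So is its even extension.

As in [HTW], we now regard $H$ as a known function. The map $M\mapsto-(\det M)^{-p}$ is concave on positive definite matrices. On the set $\{cI\le M\le CI\}$ it is the infimum of its tangent affine functions at points of that set. So $\zeta$ satisfies, almost everywhere in a full neighborhood, an equation
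$$\zeta_t=\inf_\alpha\big(a^{ij}_\alpha\zeta_{ij}+f_\alpha\big).$$
This equation is uniformly parabolic, and $a_\alpha^{ij}$, $f_\alpha$ are uniformly Hölder continuous.

An almost-everywhere solution with bounded weak derivatives $D^2\zeta$ and $\zeta_t$ is a viscosity solution [CKS]. Viscosity solutions of such Bellman equations are $C^{2+\gamma}$ in the interior for some $\gamma>0$ [W]. ∎

From now on we take $\gamma<\min\{\gamma_0(n,b+2),\,4/\sigma\}$.

### 5.2. Tangential smoothness

If $U\in C^{2+\gamma}$ is even in $s$, then
$$U_s/s=\int_0^1U_{ss}(x,\theta s,t)\,d\theta.$$
Hence $[U_s/s]_\gamma\le[U]_{2+\gamma}$. Also $M_{in}[U]=0$ on $\{s=0\}$ for $i<n$.

**Lemma 13.** *Let $P=-\partial_t+a^{ij}M_{ij}[\,\cdot\,]$, where $(a^{ij})\in C^\gamma$ is uniformly positive definite and $a^{in}=0$ on $\{s=0\}$ for $i<n$. For small $r_0$, every even $U\in C^{2+\gamma}$ supported in $\overline{Q_{r_0}}$ satisfies*
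$$\|U\|_{C^{2+\gamma}}\le C\|PU\|_{C^\gamma}.\tag{14}$$
*Every even $U\in C^{2+\gamma}(\overline{Q_{r_0}})$ satisfies*
$$\|U\|_{C^{2+\gamma}(Q_{r_0/2})}\le C\big(\|PU\|_{C^\gamma(Q_{r_0})}+\|U\|_{L^\infty(Q_{r_0})}\big).\tag{15}$$
*Here $r_0$ and $C$ depend on the coefficients only through their ellipticity and $C^\gamma$ norms.*

*Proof.* Freeze the coefficients at the origin. After a linear change of $x$ and a dilation of $s$, the frozen operator is
$$P_0=-\partial_t+\Delta+\frac bs\,\partial_s.$$
We prove that $[U]_{2+\gamma}\le C[P_0U]_\gamma$ for compactly supported even $U$, by Simon's scaling argument [Si].

If this fails, there are $U_k$ with $[U_k]_{2+\gamma}=1$ and $[P_0U_k]_\gamma\to0$. Put $H_k=\partial_sU_k/s$. The Schauder estimate for the heat operator gives $[H_k]_\gamma\ge c$. After rescaling and translating in $(x,t)$, the values of $H_k$ differ by at least $c/2$ at two points of $\{s\ge0\}$ at parabolic distance one. One of these points is $(0,s_k,0)$.

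Since $\partial_sU_k=0$ on $\{s=0\}$ and $[U_k]_{2+\gamma}=1$, for $s>0$ we have
$$|DH_k|\le Cs^{\gamma-1},\qquad|H_k(x,s,t)-H_k(x,s,t')|\le Cs^{-1}|t-t'|^{(1+\gamma)/2}.$$
So $s_k$ is bounded.

Subtract from $U_k$ its parabolic Taylor polynomial of degree two at the origin. This polynomial is even, and it changes $H_k$ and $P_0U_k$ only by constants. A subsequence then converges to an entire solution of $P_0U=0$. The function $H=U_s/s$ is non-constant and satisfies
$$[H]_\gamma\le1,\qquad -H_t+\Delta H+\frac{b+2}{s}H_s=0\quad\text{for }s>0.$$
Apply Lemma 11 to $H$ minus a constant, on cylinders $Q_R^+$ with any fixed top time. This gives $[H]_{\gamma_0;Q^+_{R/2}}\le CR^{\gamma-\gamma_0}$, which tends to zero as $R\to\infty$. So $H$ is constant, a contradiction.

For $U$ supported in $\overline{Q_{r_0}}$, freezing the coefficients causes an error of at most $Cr_0^\gamma[U]_{2+\gamma}$. This can be absorbed, which gives (14). The usual cutoff and interpolation argument, with cutoffs even in $s$, gives (15). ∎

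Difference quotients of $\zeta$ in $x$ or $t$ are even and uniformly bounded. By (12), they solve equations of the type in Lemma 13, with coefficients and right-hand sides bounded in $C^\gamma$. So (15) gives $\zeta_{x_i},\zeta_t\in C^{2+\gamma}$.

The derivatives $\partial_x$ and $\partial_t$ commute with $M[\,\cdot\,]$, and all $x$-derivatives of $f$ lie in $C^\gamma$. Repeating the argument, we obtain
$$\partial^\alpha_{x,t}\zeta\in C^{2+\gamma}\quad\text{for every multi-index }\alpha.\tag{16}$$
The argument applies about each nearby point of $\{s=0\}$. So (16) holds in one fixed neighborhood of $(x_0,0,t_0)$.

### 5.3. Analyticity

**Proposition 14.** *The function $\zeta$ is real analytic in $x$ near $(x_0,0,t_0)$.*

*Proof.* We use Angenent's parameter trick [An], localized as in [EPS]. Center $Q_{r_0}$ at $(x_0,0,t_0)$. Let $\mathcal X$ be the Banach space of even $C^{2+\gamma}$ functions supported in $\overline{Q_{r_0}}$. Take an even $\chi\in C_c^\infty(Q_{r_0})$ with $\chi=1$ on $Q_{r_0/2}$.

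For small $\lambda\in\mathbb R^{n-1}$ put
$$\Xi_\lambda(x,s,t)=(x+\chi\lambda,s,t),\qquad U_\lambda=\zeta\circ\Xi_\lambda-\zeta .$$
By (16), $\lambda\mapsto U_\lambda$ is a $C^\infty$ map into $\mathcal X$.

For each variable $a\in\{x_1,\dots,x_{n-1},s,t\}$, we have $(\partial_a\zeta)\circ\Xi_\lambda=\partial_a^\lambda(\zeta\circ\Xi_\lambda)$, where
$$\partial^\lambda_a=\partial_a-\frac{\chi_a}{1+\lambda\cdot D_x\chi}\,\lambda\cdot D_x .$$
Let $M^\lambda$ be the operator $M$ with each $\partial_a$ replaced by $\partial^\lambda_a$. Define
$$\mathcal G(\lambda,U)=\partial_t^\lambda(\zeta+U)+(f\circ\Xi_\lambda)\,\big(\det M^\lambda[\zeta+U]\big)^{-p}.$$
The space $C^\gamma$ is a Banach algebra containing $\chi_s/s$ and $|s|^{4/\sigma}$. Hence $\mathcal G:\mathbb R^{n-1}\times\mathcal X\to C^\gamma(\overline{Q_{r_0}})$ is real analytic near $(0,0)$. By (12), $\mathcal G(\lambda,U_\lambda)=0$.

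The operator $-D_U\mathcal G(0,0)$ has the form $P$ of Lemma 13. By (14) it is bounded below. The same is then true of $D_U\mathcal G$ at nearby points, uniformly.

Fix a small $\lambda_0$ and a unit vector $e$. Let $c_k$ be the Taylor coefficients at $\tau=0$ of the curve $(\lambda_0+\tau e,\,U_{\lambda_0+\tau e})$. Let $\mathcal G_j=D^j\mathcal G(c_0)/j!$, so that $\|\mathcal G_j\|\le A^j$ for a fixed $A$. For $k\ge2$ we have $c_k\in\{0\}\times\mathcal X$ and
$$\mathcal G_1c_k=-\sum_{j\ge2}\ \sum_{\substack{k_1+\dots+k_j=k\\ k_i\ge1}}\mathcal G_j(c_{k_1},\dots,c_{k_j}).$$
By induction $\|c_k\|\le a_k$, where $a(\tau)=\sum_{k\ge1}a_k\tau^k$ solves
$$a=C\tau+C\sum_{j\ge2}(Aa)^j .$$
This series converges, by the scalar implicit function theorem. So $\|c_k\|\le C^k$, uniformly in $\lambda_0$ and $e$, and $\lambda\mapsto U_\lambda$ is analytic.

On $Q_{r_0/2}$ we have $U_\lambda=\zeta(x+\lambda,s,t)-\zeta(x,s,t)$. The proposition follows. ∎

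## 6. Proof of Theorem 1

**Part 1.** By (13), (16) and Proposition 14, the function $\phi=\zeta|_{s=0}$ is smooth in $(x,t)$, analytic in $x$, and satisfies $D^2\phi>0$. The point of $\Gamma_t$ with normal $(x,1)$ is
$$(D\phi,\ \phi-x\cdot D\phi).$$
Solve $y'=D\phi(x,t)$ for $x$. This represents $\Gamma_t$ near $y_0$ as a graph over $y'$. The graph function is smooth in $(y',t)$, analytic in $y'$, and has negative definite Hessian.

**Part 2.** Use the variable $\rho=z^{-\sigma}=(\sigma s/2)^2$. Then
$$\zeta_\rho=\frac{2}{\sigma^2}\frac{\zeta_s}s,\qquad\rho\zeta_{\rho\rho}=\frac1{\sigma^2}\Big(\zeta_{ss}-\frac{\zeta_s}{s}\Big),$$
$$M_{nn}=\sigma^2\rho\zeta_{\rho\rho}+\sigma(1+\sigma)\zeta_\rho,\qquad M_{in}=\sigma\sqrt\rho\,\zeta_{\rho i}\quad(i<n).$$
Let $\mathcal A_j$ be the algebra of functions whose derivatives $\partial_\rho^i\partial_{x,t}^\alpha$ are continuous up to $\rho=0$ for all $i\le j$ and all $\alpha$. By (16), the functions $\zeta$, $\zeta_\rho$ and $\rho\zeta_{\rho\rho}$ lie in $\mathcal A_0$. On $\{\rho=0\}$ we have $\rho\zeta_{\rho\rho}=0$. So $k:=(1+\sigma)\zeta_\rho$ equals $M_{nn}/\sigma>0$ there.

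By (7), the contact point and the pressure are
$$y'=D_x\zeta,\qquad y_n=\zeta-x\cdot D_x\zeta+\sigma\rho\zeta_\rho,\qquad g=\rho\,k^{\sigma/(1+\sigma)}.\tag{17}$$
These are $C^1$ functions of $(x,\rho,t)$ up to $\rho=0$. At points with $\rho=0$,
$$\xi\cdot dy=k\,d\rho+\phi_t\,dt .$$
So the map $(x,\rho,t)\mapsto(y,t)$ has Jacobian $k\det D^2\phi>0$ there.

This map sends $\{\rho=0\}$ to $\Gamma$ and $\{\rho>0\}$ into $\{v>0\}$. It is therefore a $C^1$ diffeomorphism onto a one-sided neighborhood of $(y_0,t_0)$. Hence $g$ is $C^1$ up to $\Gamma$, and
$$Dg=k^{-1/(1+\sigma)}\,\xi\neq0\qquad\text{on }\Gamma.\tag{18}$$

Now suppose that $2/\sigma$ is an integer. Then $f$ is smooth in $(x,\rho)$. Expanding the determinant in (12) gives
$$\rho\zeta_{\rho\rho}+\Big(1+\frac1\sigma\Big)\zeta_\rho=\mathcal R:=\rho\,(D_x^2\zeta)^{-1}(D_x\zeta_\rho,D_x\zeta_\rho)+\frac{(-f/\zeta_t)^{1/p}}{\sigma^2\det D_x^2\zeta}.$$
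Since $\zeta_\rho$ is bounded, it follows that
$$\zeta_\rho=\int_0^1\theta^{1/\sigma}\,\mathcal R(x,\theta\rho,t)\,d\theta .$$
If $\zeta_\rho,\rho\zeta_{\rho\rho}\in\mathcal A_j$, then $\partial_\rho\mathcal R\in\mathcal A_j$, so $\mathcal R\in\mathcal A_{j+1}$. The last two displays then give $\zeta_\rho,\rho\zeta_{\rho\rho}\in\mathcal A_{j+1}$.

By induction, $\zeta$ is smooth in $(x,\rho,t)$ up to $\rho=0$. By (17), $g$ is smooth up to $\Gamma$.

**Part 3.** On $\{\rho=0\}$, equation (12) reads
$$-\phi_t=(\sigma k\det D^2\phi)^{-p}.$$
The inward speed of $\Gamma_t$ is $-\phi_t/|\xi|$, and $\mathcal K_{\Gamma_t}=|\xi|^{-n-1}/\det D^2\phi$. By (18), $k=(|\xi|/|Dg|)^{1+\sigma}$. Since $(n-\sigma)p=1$, these identities give the stated speed. ∎

## 7. Proof of Corollary 3

By Theorem 1, it suffices to show that $F_t\cap\Gamma_0=\emptyset$ for $0<t<T$. Suppose instead that $0\in F_t\cap\Gamma_0$. Choose $e_n$ so that $F_0\subset\{y_n\le0\}$. In case (a), choose it so that $F_0\subset\overline{B_R(-Re_n)}$.

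Put $u(\xi,t')=h((\xi,-1),t')$ for $\xi\in\mathbb R^n$. Then $0\le u(\cdot,t')\le u(\cdot,0)$ for $t'\le t$. For small $\lambda>0$, let
$$E_\lambda=\{v(\cdot,0)\le\lambda\},\qquad d_\lambda=\max\Big\{\lambda,\ \sup_{E_\lambda}d\Big\}.$$
Set $j=n+1$ in case (a) and $j=2$ in case (b). In both cases $j>\sigma$, so the hypothesis gives
$$d_\lambda^{\,j}=o(\lambda^\sigma)\qquad\text{as }\lambda\to0.\tag{19}$$

With $c$ small, define
$$S=\big\{\xi:\ |\xi'|\le c\lambda\ell,\ \ c\lambda/d_\lambda\le\xi_n\le2c\lambda/d_\lambda\big\},$$
where $\ell=d_\lambda^{-1/2}$ in case (a) and $\ell=1$ in case (b). Then $S\subset B_1$ and $|S|^2\approx\lambda^{2n}d_\lambda^{-j}$.

For $\xi\in S$ and $y\in E_\lambda$ we have $\xi\cdot y\le\lambda$. In case (a) this follows from
$$\xi\cdot y\le d_\lambda|\xi|+R(|\xi|-\xi_n)\le d_\lambda|\xi|+\frac{R|\xi'|^2}{2\xi_n}.$$
In case (b) it follows from $y_n\le d_\lambda$ and $|y'|\le C$.

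If $\lambda<v(y,0)<\infty$, then $\lambda y/v(y,0)\in E_\lambda$ by convexity, so $\xi\cdot y\le v(y,0)$. Therefore $0\le u\le\lambda$ on $S\times[0,t]$.

Let $\hat u$ be the corresponding function for a smooth flow so close to $K_t$ that $|\hat u|\le2\lambda$ on $S\times[0,t]$. By (2), $-\hat u_t\le C\lambda$ on $S\times\{t/2\}$. By (1), $\det D^2\hat u\ge c\lambda^{-1/p}$ there. Lemma 4 gives $|S|^2\le C\lambda^{n+1/p}$, that is,
$$\lambda^\sigma\le Cd_\lambda^{\,j}.$$
This contradicts (19). ∎
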